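\documentclass[11pt]{amsart}

\usepackage{amsthm}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}

\title{A converse to Nash's embedding theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $k\geq 3$ we prove that a Riemannian $n$-manifold is isometric to a $\Cl^k$ submanifold of a Euclidean space if and only if its metric is of class $\Cl^k$ in suitable coordinates. The Euclidean space can then be chosen of dimension $\max\{n(n+5)/2,\,n(n+3)/2+5\}$.
\end{abstract}

\maketitle

\section{Introduction}

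By Nash's theorem a manifold with a Riemannian metric of class $\Cl^k$, $k\geq 3$, is isometric to a $\Cl^k$ submanifold of a Euclidean space \cite{Na56}. On the other hand, the first fundamental form of a $\Cl^k$ parametrization is in general only of class $\Cl^{k-1}$. So one derivative is lost on the way from metrics to submanifolds and back, and Nash's theorem does not say which Riemannian manifolds occur as $\Cl^k$ submanifolds. In this paper we answer this question.

In the H\"older classes $\Cl^{k,\alpha}$ with $k\geq 2$ and $0<\alpha<1$ the answer is known. Jacobowitz extended Nash's theorem to these classes \cite{Ja72}, and by results of Sabitov--\v{S}efel \cite{SS76} and DeTurck--Kazdan \cite{DK81} the lost derivative reappears in harmonic coordinates. The reason is that the curvature is of class $\Cl^{k-2,\alpha}$ by the Gauss equation, so that Schauder estimates apply. For $\alpha\in\{0,1\}$, and thus in the classes considered by Nash, there are no such estimates, and harmonic coordinates can even make a metric less regular \cite{SS76}, cf.\ \cite[Section~1.3]{KL21}. Nevertheless, Lange showed that the geodesic flow of a $\Cl^k$ submanifold, $k\geq 2$, is of class $\Cl^{k-1}$, just as if the metric were of class $\Cl^k$ \cite{La24}.

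We show that for $k\geq 3$ the metric actually is of class $\Cl^k$ in suitable coordinates. Moreover, we describe the induced metrics by a linear condition, and we lower the dimension in Nash's theorem. Manifolds are connected, second countable and without boundary. We write $\Cl^{k,0}=\Cl^k$ and
\[
 q(n)=\max\{n(n+5)/2,\; n(n+3)/2+5\}.
\]

\begin{thm}\label{thm:main}
Let $k\geq 2$ and $\alpha\in[0,1]$ with $k+\alpha>2$. For a continuous Riemannian metric $g$ on a smooth manifold $M$ of dimension $n\geq 2$ the following are equivalent.
\begin{enumerate}
\item[(a)] Every point has a neighborhood with a $\Cl^{k,\alpha}$ isometric immersion into a Hilbert space, or into a pseudo-Riemannian manifold with a $\Cl^{k,\alpha}$ metric.
\item[(b)] In a smooth chart around every point
\[
 g_{ij}=h_{ij}+\tfrac12(\partial_i\omega_j+\partial_j\omega_i)
\]
with functions $h_{ij}$ and $\omega_i$ of class $\Cl^{k,\alpha}$.
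\item[(c)] Around every point there is a $\Cl^{k,\alpha}$ chart in which the coefficients of $g$ are of class $\Cl^{k,\alpha}$.
\item[(d)] There is a $\Cl^{k,\alpha}$ isometric embedding of $(M,g)$ into $\R^{q(n)}$.
\end{enumerate}
\end{thm}

In particular, the hypothesis of Nash's theorem is also necessary.

\begin{cor}\label{cor:nash}
For $k\geq 3$ a Riemannian manifold is isometric to a $\Cl^k$ submanifold of a Euclidean space if and only if it is isometric to a smooth manifold with a $\Cl^k$ Riemannian metric.
\end{cor}

In the charts from (c) the geodesic vector field is of class $\Cl^{k-1,\alpha}$. For $k\geq 3$ Lange's theorem thus becomes a case of the differentiable dependence of solutions of ODEs on initial conditions. In the same way every intrinsic result about $\Cl^k$ metrics applies to $\Cl^k$ submanifolds. Theorem~\ref{thm:main} also shows that for $k\geq 3$ the class of manifolds with a $\Cl^k$ Riemannian metric is closed, up to isometry, under passing to $\Cl^k$ submanifolds. Moreover, a positive definite difference of two metrics induced by $\Cl^k$ maps into Euclidean spaces is again induced by such a map.

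The dimension in (d) compares with earlier results as follows. Nash obtained $n(3n+11)/2$ for closed manifolds. Gromov obtained $n^2+10n+3$ for metrics of any smoothness greater than $2$, and $(n+2)(n+3)/2$ for smoothness greater than $4$ \cite[Sections~3.1.1, 3.1.7]{Gr86}. G\"unther reached $q(n)$ for $\Cl^\infty$ metrics \cite{Gu89b,Gu91}. For $\Cl^3$ and $\Cl^4$ metrics all earlier bounds known to us grow at least like $n^2$, so (d) asymptotically halves them. We do not claim that $q(n)$ is optimal.

The arguments of \cite{DK81} and \cite{La24} rest on the regularity of the curvature. Corollary~\ref{cor:nash} cannot be obtained from this information alone.

\begin{thm}\label{thm:curv}
For all $k\geq 3$ and $n\geq 2$ there is a $\Cl^{k-1}$ Riemannian metric on the $n$-torus with curvature tensor of class $\Cl^{k-2}$ which is isometric neither to a manifold with a $\Cl^k$ metric nor to a $\Cl^k$ submanifold of a Hilbert space.
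\end{thm}

The proof of Theorem~\ref{thm:main} starts from a decomposition of a product $da\cdot df$ into a tensor and a symmetrized derivative as in (b). Such a decomposition is the core of G\"unther's proof of Nash's theorem \cite{Gu89a}. He obtains it by inverting an elliptic operator, which requires $0<\alpha<1$. We use Bony's paraproducts \cite{Bo81} instead, which were applied to isometric embeddings in H\"older classes by H\"ormander \cite{Ho90}. Our point is that the paraproducts which occur are also bounded for $\alpha\in\{0,1\}$, because their top order terms telescope. The coordinates in (c) then come from the inverse function theorem in Banach spaces, see Section~\ref{sec:converse}.

For (d) we cover $M$ by very small balls. After rescaling, $g$ is almost constant on each of them. A compactness argument shows that G\"unther's construction for smooth metrics can be carried out on these balls with bounds that do not depend on their size. Once the balls are small enough, the remaining error is removed by a contraction that needs no additional dimensions, see Section~\ref{sec:embedding}. Theorem~\ref{thm:curv} is proved in Section~\ref{sec:curv}.

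Our method does not cover the classes $\Cl^2$ and $\Cl^{1,1}$, and so it does not recover the case $k=2$ of \cite{La24}. Questions about the class $\Cl^{1,1}$ were raised by Kapovitch--Lytchak \cite[Problem~1.10]{KL21}. At that level Cheng constructed complete manifolds of bounded curvature and positive injectivity radius without Euclidean isometric immersions of bounded mean curvature \cite{Ch26}. This is the closest relative of Theorem~\ref{thm:curv} that we know.

\section{Preliminaries and proof of the converse}\label{sec:converse}

The implications (c)$\Rightarrow$(a) and (d)$\Rightarrow$(a) are trivial; for the first one the chart itself is the immersion. In this section we prove (a)$\Rightarrow$(b)$\Rightarrow$(c) and Corollary~\ref{cor:nash}.

\subsection{Symmetrized derivatives}\label{sub:sym}
Set $s=k+\alpha$. Let $X$ be the Banach algebra of functions on $\R^n$ with finite $\Cl^{k,\alpha}$ norm, where continuity of the $k$-th derivatives is always required. We use the same letter for maps and tensors with components in $X$, and we write $\|\cdot\|_X$ also for the corresponding norm on a ball. Since $k\geq 2$, compositions of $\Cl^{k,\alpha}$ maps and inverses of $\Cl^{k,\alpha}$ maps with invertible differential are locally of class $\Cl^{k,\alpha}$. We denote the open ball of radius $R$ about $0\in\R^n$ by $B_R$ and the Euclidean metric by $\delta$.

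The symmetric product of one-forms is denoted by a dot. For vector valued maps it includes the scalar product of the target, so that $du\cdot du$ is the metric induced by $u$. For a one-form $\omega$ on $\R^n$ we set $(S\omega)_{ij}=\frac12(\partial_i\omega_j+\partial_j\omega_i)$. Then
\[
 S(f\omega)=df\cdot\omega+fS\omega,\qquad S(df)=D^2f.
\]
If $\bar g$ is a smooth metric with Christoffel symbols $\Gamma$, then its symmetrized covariant derivative is $\bar S\omega=S\omega-\Gamma\omega$, where $(\Gamma\omega)_{ij}=\sum_l\Gamma^l_{ij}\omega_l$. For a smooth function $\theta$ we have
\begin{equation}\label{eq:patch}
 \theta(h+S\omega)=(\theta h-d\theta\cdot\omega+\theta\,\Gamma\omega)+\bar S(\theta\omega).
\end{equation}
By a partition of unity, (b) is therefore equivalent to a global identity $g=h+\bar S\omega$ with $h$ and $\omega$ of class $\Cl^{k,\alpha}$. In particular, it does not depend on the smooth chart.

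Condition (b) improves under rescaling. If $g=h+S\omega$ on a ball about $0$, then for fixed $R$ and small $t>0$ we have on $\bar B_R$
\begin{equation}\label{eq:rescale}
 g(t\,\cdot)=g(0)+h_t+S\omega_t,\qquad
 \|h_t\|_X+\|\omega_t\|_X\leq C_R\,t\,(\|h\|_X+\|\omega\|_X),
\end{equation}
where $h_t(y)=h(ty)-h(0)$ and $\omega_t(y)=t^{-1}(\omega(ty)-\omega(0))-D\omega(0)y$.

\subsection{Paraproducts}
Fix $\rho\in\Cl^\infty_c(\R^n)$ with integral one whose moments of order $1,\dots,k$ vanish. For a function $f$ and $j\geq 0$ set
\[
 P_jf=2^{jn}\rho(2^j\cdot)*f,\qquad \Delta_jf=P_{j+1}f-P_jf .
\]
Let $\sigma=\min\{s-2,1\}>0$. The derivatives of order at most two of an element of $X$ have finite $\Cl^{0,\sigma}$ norm. This is where we need $k+\alpha>2$.

\begin{lem}\label{lem:para}
The series
\[
 T(a,f)=\sum_{j\geq0}P_ja\,\Delta_jf,\qquad T'(a,f)=\sum_{j\geq0}P_{j+1}a\,\Delta_jf
\]
converge in $\Cl^1$ and define bounded bilinear maps $\Cl^{0,\sigma}\times X\to X$.
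\end{lem}

\begin{proof}
We treat $T$; the proof for $T'$ is the same. Let $a$ and $f$ have norm one. The operator $\Delta_j$ annihilates polynomials of degree at most $k$, and $D^lP_j$ annihilates constants for $l\geq 1$. Hence Taylor's formula gives
\begin{gather*}
 |D^l\Delta_jf|\leq C_l2^{j(l-s)}\quad(l\geq0),\\
 |a-P_ja|\leq C2^{-j\sigma},\qquad |D^lP_ja|\leq C_l2^{j(l-\sigma)}\quad(l\geq1).
\end{gather*}
By the Leibniz rule the terms $e_j=P_ja\,\Delta_jf$ satisfy
\begin{equation}\label{eq:leibniz}
 |D^le_j|\leq C_l2^{j(l-s)},\qquad |D^le_j-a\,D^l\Delta_jf|\leq C_l2^{j(l-s-\sigma)}.
\end{equation}
In particular, the series converges in $\Cl^l$ for all integers $l<s$.

If $0<\alpha<1$, then the first estimate yields
\[
 \sum_j|D^ke_j(x)-D^ke_j(y)|\leq C\sum_j\min\{2^{-j\alpha},2^{j(1-\alpha)}|x-y|\}\leq C'|x-y|^\alpha,
\]
which proves the claim. If $\alpha\in\{0,1\}$, then $s$ is an integer, and the second estimate with $l=s$ shows that
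\[
 D^s\sum_{j<J}e_j=a\,(D^sP_Jf-D^sP_0f)+\sum_{j<J}R_j,\qquad |R_j|\leq C2^{-j\sigma},
\]
with continuous $R_j$. The right hand side is bounded independently of $J$, because $D^sf\in L^\infty$. So $T(a,f)$ is bounded in $\Cl^{s-1,1}$, which settles the case $\alpha=1$. For $\alpha=0$ the derivative $D^sf$ is continuous. Then the right hand side converges locally uniformly, and $T(a,f)$ is of class $\Cl^s$.
\end{proof}

Let $Z$ be the Banach space of pairs $(h,\omega)$ of a symmetric two-tensor and a one-form with components in $X$. We set $\pi(h,\omega)=h+S\omega$.

\begin{lem}\label{lem:split}
There are bounded bilinear maps $Q:X\times X\to Z$ and $\mu:X\times Z\to Z$ with
\[
 \pi Q(a,f)=da\cdot df,\qquad \pi\mu(a,z)=a\,\pi z .
\]
The statement about $Q$ also holds for maps $a,f$ into a Hilbert space.
\end{lem}

\begin{proof}
We write $da\cdot df=\lim_j dP_ja\cdot dP_jf$ as a telescoping sum,
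\[
 da\cdot df=dP_0a\cdot dP_0f+\sum_{j\geq0}\big(dP_ja\cdot d\Delta_jf+dP_{j+1}f\cdot d\Delta_ja\big).
\]
Here $dP_ja\cdot d\Delta_jf=S(\Delta_jf\,dP_ja)-\Delta_jf\,D^2P_ja$, and likewise for the other term. Thus $da\cdot df=h+S\omega$ with
\[
 h=dP_0a\cdot dP_0f-T(D^2a,f)-T'(D^2f,a),\qquad \omega=T(da,f)+T'(df,a).
\]
By Lemma~\ref{lem:para} we can set $Q(a,f)=(h,\omega)$. This argument and the proof of Lemma~\ref{lem:para} remain valid if products of numbers are replaced by scalar products in a Hilbert space.

Telescoping $P_ja\,dP_jf$ in the same way gives $a\,df=dT(a,f)+\beta(a,f)$, where the one-form
\[
 \beta(a,f)=P_0a\,dP_0f-T(da,f)+T'(df,a)
\]
defines a bounded bilinear map $X\times X\to X$. We apply this to the one-forms $\omega_l\,da$ in the identity $aS\omega=S(a\omega)-\sum_l(\omega_l\,da)\cdot dx_l$. Since $dF\cdot dx_l=S(F\,dx_l)$ for any function $F$, we can set
\[
 \mu(a,(h,\omega))=\Big(ah-\sum_l\beta(\omega_l,a)\cdot dx_l,\;\; a\omega-\sum_lT(\omega_l,a)\,dx_l\Big).\qedhere
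\]
\end{proof}

\subsection{Induced metrics}
We prove (a)$\Rightarrow$(b). The claim is local, so we work in a chart and multiply all functions by a cutoff. If $u$ is an isometric immersion into a Hilbert space, then $g=\pi Q(u,u)$ near the given point. If the target is a pseudo-Riemannian manifold with metric coefficients $G_{il}$, then the functions $G_{il}\circ u$ are of class $\Cl^{k,\alpha}$, and near the given point
\[
 g=\sum_{i,l}(G_{il}\circ u)\,du_i\cdot du_l=\pi\sum_{i,l}\mu\big(G_{il}\circ u,\,Q(u_i,u_l)\big).
\]
In both cases (b) holds.

\subsection{Coordinates}\label{sub:coord}
We prove (b)$\Rightarrow$(c). Choose a smooth chart centered at the given point with $g(0)=\delta$. After rescaling the chart and multiplying $g$ by a constant, we can assume by \eqref{eq:rescale} and a cutoff that $g=\delta+\pi z$ on $B_1$, where $z\in Z$ is as small as we like.

For $(b,v)\in Z$ we regard $v$ also as a map $\R^n\to\R^n$, and we set $\varphi=\mathrm{id}+v$ and
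\[
 \Psi(b,v)=(b,2v)+\sum_iQ(v_i,v_i)+\sum_{i,l}\mu\big(b_{il},\,(0,2v_l\,dx_i)+Q(v_i,v_l)\big).
\]
Expanding the right hand side below shows that
\begin{equation}\label{eq:pullback}
 \delta+\pi\Psi(b,v)=\sum_{i,l}(\delta_{il}+b_{il})\,d\varphi_i\cdot d\varphi_l .
\end{equation}
The map $\Psi:Z\to Z$ is a continuous polynomial of degree three with $\Psi(0)=0$, and its linear part $(b,v)\mapsto(b,2v)$ is invertible. By the inverse function theorem there is a small $(b,v)$ with $\Psi(b,v)=z$. Then $\varphi$ is a $\Cl^{k,\alpha}$ diffeomorphism. By \eqref{eq:pullback} the coefficients of $g$ in the chart $\varphi|_{B_1}$ are $(\delta_{il}+b_{il})\circ\varphi^{-1}$, and these are of class $\Cl^{k,\alpha}$. This proves (c).

\begin{proof}[Proof of Corollary~\ref{cor:nash}]
One direction is Nash's theorem, or (c)$\Rightarrow$(d). For the other one recall Whitney's theorem that every maximal $\Cl^l$ atlas, $l\geq1$, contains a smooth atlas \cite[Chapter~2]{Hi76}. So we can apply (a)$\Rightarrow$(c) to a $\Cl^k$ submanifold. A transition map $\psi$ between two of the resulting charts is a $\Cl^k$ isometry between $\Cl^k$ metrics. It satisfies
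\begin{equation}\label{eq:christoffel}
 \partial_i\partial_j\psi_l=\sum_a\Gamma^a_{ij}\,\partial_a\psi_l-\sum_{a,b}(\tilde\Gamma^l_{ab}\circ\psi)\,\partial_i\psi_a\,\partial_j\psi_b,
\end{equation}
where $\Gamma$ and $\tilde\Gamma$ are the Christoffel symbols in the two charts. Hence $\psi$ is of class $\Cl^{k+1}$. In a smooth atlas compatible with this $\Cl^{k+1}$ atlas the metric is still of class $\Cl^k$.
\end{proof}

\begin{rem}
So far we have only used that $g$ is nondegenerate: in Section~\ref{sub:coord} one can replace $\delta$ by any constant nondegenerate symmetric form. Thus (a), (b) and (c) are equivalent in every signature. For instance, a timelike $\Cl^k$ submanifold of Minkowski space, $k\geq3$, has a $\Cl^k$ Lorentzian metric in suitable coordinates.
\end{rem}

\section{The embedding}\label{sec:embedding}

In this section we prove (b)$\Rightarrow$(d). We write $q=q(n)$.

\subsection{Free maps}
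A smooth map $u$ into $\R^q$ is called \emph{free} if the $n(n+3)/2$ vectors $\partial_iu$ and $\partial_i\partial_ju$, $i\leq j$, are linearly independent at every point. Given a smooth metric $\bar g$ with Hessian $\bar\nabla^2$, let $v=E_u(h,\omega)$ be the pointwise solution of least norm of the linear system
\[
 2\langle v,du\rangle=\omega,\qquad -2\langle v,\bar\nabla^2u\rangle=h .
\]
Then $E_u$ is a bundle map whose coefficients depend smoothly on the two-jet of $u$. As in \cite{Na56,Gu89a}, applying $\bar S$ to the first equation gives
\begin{equation}\label{eq:linear}
 2\,du\cdot dv=h+\bar S\omega .
\end{equation}

We use the following local step of G\"unther's proof of the smooth embedding theorem \cite{Gu89b,Gu91}. Expositions can be found in \cite[Chapter~1]{HH06} and \cite{Ze16}.

\begin{fact}[G\"unther]\label{fact:guenther}
Let $u$ be a smooth free embedding of an $n$-manifold into $\R^q$ with $q\geq n(n+3)/2+5$. Let $U$ be a relatively compact coordinate ball, $a\in\Cl_c^\infty(U)$ and $\eta>0$. Then there is a smooth free embedding $u'$ into $\R^q$ with $u'=u$ outside $U$, $|u'-u|<\eta$ and $du'\cdot du'=du\cdot du+a^4dx_1^2$.
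\end{fact}

We need a uniform version of it. Compactness refers to the $\Cl^\infty$ topology.

\begin{lem}\label{lem:uniform}
Let $\xi$ be a linear function on $\R^n$ of norm one and let $\eta>0$. Let $\mathcal K$ be a compact set of pairs $(u,a)$, where $u:\bar B_3\to\R^q$ is a free embedding and $a$ is a smooth function supported in $\bar B_1$. Then there is a compact set $\mathcal K'$ of free embeddings of $\bar B_3$ such that for each $(u,a)\in\mathcal K$ there is a smooth map $w$ supported in $\bar B_2$ with $|w|<\eta$, $u+w\in\mathcal K'$ and
\[
 d(u+w)\cdot d(u+w)=du\cdot du+a^4d\xi^2 .
\]
\end{lem}

\begin{proof}
We use the Nash--Moser theorem in the following form \cite[Theorem~III.1.1.3]{Ha82}. Let $\Phi$ be a smooth tame map from an open subset $\mathcal O$ of a tame Fr\'echet space to a tame Fr\'echet space, and suppose that its differential has a smooth tame family of right inverses. Then every point of $\Phi(\mathcal O)$ has a neighborhood on which $\Phi$ has a continuous right inverse with values in $\mathcal O$.

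The smooth functions on $\bar B_3$, and those among them supported in $\bar B_2$, form tame spaces \cite[Section~II.1.3]{Ha82}. Let $\mathcal O$ be the open set of pairs $(u,w)$ of smooth maps $\bar B_3\to\R^q$, with $w$ supported in $\bar B_2$, for which $|w|<\eta$ and $u+w$ is a free embedding. Set
\[
 \Phi(u,w)=(u,\;2\,du\cdot dw+dw\cdot dw).
\]
We regard the second component as a symmetric tensor supported in $\bar B_2$. By \eqref{eq:linear} a right inverse of $D\Phi(u,w)$ is
\[
 (\dot u,\dot h)\mapsto\big(\dot u,\;E_{u+w}(\dot h-2\,dw\cdot d\dot u,\,0)\big).
\]
It respects the support condition. Both $\Phi$ and this family are nonlinear differential operators, and so they are smooth tame.

For $(u,a)\in\mathcal K$ we extend $u$ to a free embedding of a slightly larger open ball and apply Fact~\ref{fact:guenther} with $U=B_2$ in rotated coordinates. This shows that $(u,a^4d\xi^2)\in\Phi(\mathcal O)$. These points form a compact set. It is a finite union of compact sets on each of which $\Phi$ has a continuous right inverse. Let $\mathcal K'$ consist of the maps $u+w$ obtained from these right inverses.
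\end{proof}

\subsection{Small charts}\label{sub:charts}
Assume (b). By Nash's $\Cl^1$ embedding theorem \cite{Na54}, $(M,g/4)$ has a $\Cl^1$ isometric embedding into $\R^{2n+1}\subset\R^q$. Approximating it in the strong $\Cl^1$ topology, we find a smooth embedding $u_0:M\to\R^q$ such that the smooth metric $\bar g=4\,du_0\cdot du_0$ satisfies $\bar g/2\leq g\leq2\bar g$. Distances, balls, exponential maps and $\bar S$ now refer to $\bar g$.

For $p\in M$ we identify $T_pM$ isometrically with $\R^n$ and set $\kappa_{p,t}(y)=\exp_p(ty)$. Let $A_p$ be the matrix of $g(p)$, viewed as a constant metric on $\R^n$. Then $\delta/2\leq A_p\leq2\delta$. Choose a locally bounded function $j:M\to\mathbb N$ with relatively compact sublevel sets. For an integer $m\geq1$ consider the following conditions on $p$ and $t$.
\begin{enumerate}
\item[(i)] The map $\kappa_{p,t}$ is defined and an embedding on $\bar B_{20}$. On this ball $t^{-2}\kappa_{p,t}^*\bar g-\delta$ and $t^{-1}D^2(u_0\circ\kappa_{p,t})$ have $\Cl^{m+j(p)}$ norm at most $1/100$.
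\item[(ii)] On $\bar B_3$ we have $t^{-2}\kappa_{p,t}^*g=A_p+h+S\omega$ for some $h,\omega$ with $\|h\|_X+\|\omega\|_X\leq1/m$.
\item[(iii)] $|u_0(p)-u_0(x)|\geq\frac14\min\{\dist(p,x),t\}$ for all $x\in M$.
\end{enumerate}
They hold for all sufficiently small $t$, uniformly for $p$ in a compact set. For (i) this follows from smoothness, for (ii) from Section~\ref{sub:sym}, and for (iii) from the fact that $u_0$ is an embedding which halves lengths. So we can choose a positive $\frac1{100}$-Lipschitz function $r$ on $M$, depending on $m$, such that (i)--(iii) hold for all $p$ with $t=r(p)$. We write $\kappa_p=\kappa_{p,r(p)}$. For $R\leq20$ the set $\kappa_p(B_R)$ is the ball of radius $R\,r(p)$ about $p$.

Let $N_m\subset M$ be a maximal set of points $p$ for which the balls $\kappa_p(B_{1/4})$ are pairwise disjoint. It is locally finite, and the balls $\kappa_p(B_{2/3})$, $p\in N_m$, cover $M$. If $\kappa_p(B_4)$ meets $\kappa_{p'}(B_4)$, then $0.9\leq r(p')/r(p)\leq1.1$. For a given $p$ the number of such $p'\in N_m$ is bounded in terms of $n$, by (i) and a comparison of volumes in the chart $\kappa_p$. So we can color $N_m$ with a number of colors depending only on $n$ in such a way that the balls $\kappa_p(B_4)$ of each color are pairwise disjoint.

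To obtain bounds independent of $m$ we treat all $m$ at once. Let $\hat M$ be the disjoint union of copies $M_m$ of $M$, each with its function $r$ and its set $N_m$. Let $N$ be the union of the $N_m$, colored with the same finite set of colors. For $p\in N$, a map $v:\hat M\to\R^q$ and a one-form or two-tensor $\tau$ we define representatives on $\bar B_3$ by
\[
 [v]_p=r(p)^{-1}\,v\circ\kappa_p,\qquad [\tau]_p=r(p)^{-2}\,\kappa_p^*\tau .
\]
Then $[dv\cdot dv]_p=d[v]_p\cdot d[v]_p$. Taking representatives also commutes with $\bar S$ and with the operators $E_u$.

For each $l$ there are only finitely many pairs $(m,p)$ with $p\in N_m$ and $m+j(p)<l$. By (i) the rescaled metrics $r(p)^{-2}\kappa_p^*\bar g$ and the differentials $d[u_0]_p$, $p\in N$, are therefore bounded in $\Cl^\infty$, that is, in every $\Cl^l$. By \eqref{eq:christoffel} the same holds for the transition maps between the charts $\kappa_p|_{B_4}$. Together with the bounded overlap this gives the following gluing principle.
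\begin{enumerate}
\item[(G)] Let $\tau_p$, $p\in N$, be maps or tensors supported in $\kappa_p(\bar B_2)$. Then every representative of $\sum_p\tau_p$ has norm at most $C\sup_p\|[\tau_p]_p\|$. This holds for the norm of $X$ and for each $\Cl^l$ norm. It also holds on each $M_m$ separately, with $C$ independent of $m$.
\end{enumerate}

Finally, choose $\chi\in\Cl^\infty_c(B_1)$ that is nonnegative and positive on $\bar B_{2/3}$. Divide each function $\chi\circ\kappa_p^{-1}$ by $(\sum_{p'}(\chi\circ\kappa_{p'}^{-1})^4)^{1/4}$. This yields functions $\chi_p$ with $\sum_p\chi_p^4=1$ which are bounded in $\Cl^\infty$ in our charts. Define a smooth metric on $\hat M$ by
\[
 g_0=\sum_{p\in N}\chi_p^4\;r(p)^2\,(\kappa_p^{-1})^*A_p .
\]
Its representatives are bounded in $\Cl^\infty$ by (G), and $g_0\geq\frac25\bar g$ by (i).

\subsection{Embedding the smooth metric}
For points $x,y$ in the same copy $M_m$ set
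\[
 \ell(x,y)=\min\big\{\dist(x,y),\,\max\{r(x),r(y)\}\big\}.
\]
We call a smooth map $u:\hat M\to\R^q$ \emph{admissible} if for some $c>0$ it has the following properties.
\begin{enumerate}
\item[(A1)] The differentials $d[u]_p$, $p\in N$, are bounded in $\Cl^\infty$.
\item[(A2)] For all $p\in N$ the Gram determinant of the vectors $\partial_i[u]_p$ and $\partial_i\partial_j[u]_p$, $i\leq j$, is at least $c$ on $\bar B_3$.
\item[(A3)] $|u(x)-u(y)|\geq c\,\ell(x,y)$ whenever $x$ and $y$ lie in the same copy.
\end{enumerate}
Since the transition maps are bounded, it suffices to verify (A2) at each point of $\hat M$ in one of our charts, at the cost of decreasing $c$. If $u$ is admissible, then the maps $[u]_p-[u]_p(0)$ lie in a compact set of free embeddings of $\bar B_3$ by the Arzel\`a--Ascoli theorem.

If all representatives of a map $v$ on $M_m$ have $\Cl^1$ norm at most $\eta$, then $v$ is $C\eta$-Lipschitz and $|v|\leq C\eta\, r$. Hence
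\begin{equation}\label{eq:stable}
 |v(x)-v(y)|\leq 2C\eta\,\ell(x,y).
\end{equation}
So (A3) is stable under such perturbations for small $\eta$.

\begin{lem}\label{lem:smooth}
There is an admissible map $u$ with $du\cdot du=g_0$.
\end{lem}

\begin{proof}
\emph{Step 1: There is an admissible map $u$ with $du\cdot du\leq\bar g/3$.}
The map $u=u_0$ satisfies (A1), and it satisfies (A3) by (iii). We modify it once for each color.

The two-jets that are not free form a finite union of submanifolds of codimension at least $q-n(n+3)/2+1>n$ in the jet space. Let $\eta>0$. By Thom's transversality theorem, for every smooth map $u_*:\bar B_3\to\R^q$ there is a map $w\in\Cl^\infty_c(B_2,\R^q)$ of $\Cl^2$ norm at most $\eta$ such that $u_*+w$ is free on $\bar B_1$. The same $w$ works on a neighborhood of $u_*$, with a positive lower bound for the Gram determinant. By (A1) the maps $[u]_p-[u]_p(0)$ have compact closure. So we can choose maps $w_p$ from a finite set such that the Gram determinants of $[u]_p+w_p$ on $\bar B_1$ have a common positive lower bound. We replace $u$ by
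\begin{equation}\label{eq:update}
 u+\sum_p r(p)\,w_p\circ\kappa_p^{-1},
\end{equation}
where $p$ runs through the points of the current color. By (G) this preserves (A1). If $\eta$ is small, then it also preserves (A3), an inequality $du\cdot du\leq\theta\bar g$ with some constant $\theta<1/3$, and a positive lower bound for the Gram determinants on the balls $\kappa_p(\bar B_1)$ of the earlier colors. After the last color (A2) holds.

\emph{Step 2: Decomposition of the defect.}
The representatives of $\tau=g_0-du\cdot du\geq\bar g/15$ are bounded in $\Cl^\infty$ and take values in a compact set of positive definite forms. We use Nash's decomposition \cite{Na54}: on a neighborhood of such a set there is an identity
\[
 A=\sum_{\nu=1}^L\gamma_\nu(A)^4\,d\xi_\nu^2
\]
with fixed linear functions $\xi_\nu$ of norm one and smooth functions $\gamma_\nu$. Indeed, the forms $dx_i^2$ and $(dx_i+dx_l)^2$, $i<l$, are a basis with positive definite sum. By a linear change of variables every positive definite form is the sum of a basis of squares. Nearby forms have positive coefficients in this basis, and the resulting identities can be combined by a partition of unity consisting of fourth powers of smooth functions.

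We conclude that $\tau=\sum_p\chi_p^4\tau$ with
\[
 [\chi_p^4\tau]_p=\sum_{\nu=1}^La_{p,\nu}^4\,d\xi_\nu^2,\qquad a_{p,\nu}=(\chi_p\circ\kappa_p)\,\gamma_\nu([\tau]_p).
\]
The functions $a_{p,\nu}$ are supported in $\bar B_1$ and bounded in $\Cl^\infty$. They remain fixed from now on.

\emph{Step 3: Adding the defect.}
We modify $u$ once for each of the finitely many pairs of a color and an index $\nu$. Suppose that the current map $u$ is admissible with constant $c$. We apply Lemma~\ref{lem:uniform} with $\xi=\xi_\nu$ and $\eta=c/16$ to the closure of the set of pairs $([u]_p-[u]_p(0),a_{p,\nu})$, where $p$ has the given color. With the resulting maps $w_p$ we define $u'$ by \eqref{eq:update}. Since the supports are disjoint, this adds exactly the terms of $\tau$ with the given color and index to the induced metric. It remains to check that $u'$ is admissible.

The $w_p$ are bounded in $\Cl^\infty$, so (A1) follows from (G). Property (A2) holds on the balls $\kappa_p(\bar B_3)$ of the given color by compactness of $\mathcal K'$, and near all other points $u'=u$. For (A3) let $r(x)\geq r(y)$. If $\dist(x,y)\geq r(x)/2$, then $|u'-u|\leq2\eta r$ gives
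\[
 |u'(x)-u'(y)|\geq(c/2-4\eta)\,r(x)\geq\tfrac c4\,\ell(x,y).
\]
Suppose that $\dist(x,y)<r(x)/2$. If one of the two points lies in a ball $\kappa_p(\bar B_2)$ of the given color, then both lie in $\kappa_p(\bar B_3)$. In this case the required bound holds because the maps in the compact set of embeddings $\mathcal K'$ are uniformly bi-Lipschitz. Otherwise $u'=u$ at both points.
\end{proof}

\subsection{The correction}
Let $X_m$ be the Banach space of $\Cl^{k,\alpha}$ maps $v:M_m\to\R^q$ with finite norm $\sup_{p\in N_m}\|[v]_p\|_X$. Let $Z_m$ be the analogous space of pairs $(h,\omega)$, and set $\bar\pi(h,\omega)=h+\bar S\omega$. Let $u$ be the map from Lemma~\ref{lem:smooth}. We claim that there is a constant $C$ independent of $m$ with the following properties.
\begin{enumerate}
\item[(1)] The operator $E_u:Z_m\to X_m$ has norm at most $C$.
\item[(2)] There is a bilinear map $Q_m:X_m\times X_m\to Z_m$ of norm at most $C$ with $\bar\pi Q_m(v,v')=dv\cdot dv'$.
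\item[(3)] There is some $z_m\in Z_m$ of norm at most $C/m$ with $\bar\pi z_m=g-g_0$ on $M_m$.
\end{enumerate}
The first statement follows from (A1), (A2) and the bounds on the representatives of $\bar g$. For the other two fix $\zeta\in\Cl_c^\infty(B_2)$ with $\zeta=1$ on $\bar B_1$, and set $\theta_p=\chi_p^4\circ\kappa_p$. By Lemma~\ref{lem:split} the tensor $\chi_p^4\,dv\cdot dv'$ has the representative
\[
 \theta_p\,\pi Q\big(\zeta[v]_p,\zeta[v']_p\big)
\]
in the chart $\kappa_p$. Likewise, $g-g_0$ is the sum of the tensors
\[
 \chi_p^4\big(g-r(p)^2(\kappa_p^{-1})^*A_p\big),
\]
which by (ii) have representatives $\theta_p(h+S\omega)$ with $\|h\|_X+\|\omega\|_X\leq1/m$. In both cases we apply \eqref{eq:patch} and sum over $p$. The functions $\theta_p$ and the Christoffel symbols of $[\bar g]_p$ are bounded in $\Cl^\infty$, so (G) gives (2) and (3).

For large $m$ the map
\[
 v\mapsto E_u\big(z_m-Q_m(v,v)\big)
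\]
is therefore a contraction of the closed ball of radius $2C^2/m$ about $0$ in $X_m$. By \eqref{eq:linear} its fixed point $v$ satisfies $2\,du\cdot dv=g-g_0-dv\cdot dv$. Thus $u+v$ is a $\Cl^{k,\alpha}$ isometric immersion of $(M_m,g)$. For large $m$ it satisfies the inequality in (A3) on $M_m$ with a smaller positive constant, by \eqref{eq:stable}. So it is injective and has a continuous inverse. This finishes the proof of Theorem~\ref{thm:main}.

\section{Metrics with regular curvature}\label{sec:curv}

Let $\mathbb T=\R/2\pi\mathbb Z$. In view of condition (b), Theorem~\ref{thm:curv} reduces to the following linear statement. Its analogue for $m=0$ is due to Preiss \cite{Pr97} and McMullen \cite{Mc98}. We include a proof, which borrows the idea of nested thin strips from Burago--Kleiner \cite{BK98}.

\begin{lem}\label{lem:div}
For every integer $m\geq1$ there is a function $f\in\Cl^m(\mathbb T^2)$ of mean zero which is not the divergence of a $\Cl^{m+1}$ vector field.
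\end{lem}

\begin{proof}
Suppose otherwise. By the open mapping theorem there is some $L>0$ with the following property. If $f\in\Cl^m(\mathbb T^2)$ has mean zero and its partial derivatives of order at most $m$ are bounded by one, then $f=\dv W$ for a $\Cl^{m+1}$ vector field $W=(W_1,W_2)$ whose partial derivatives of order $m+1$ are bounded by $L$.

Choose $\psi\in\Cl^\infty_c((-1,1))$ with positive integral whose derivatives of order at most $m$ are bounded by one. Fix $\varepsilon\in(0,1)$ with $4L\varepsilon<\int\psi$, and set $F=\{t:\varepsilon\leq|t|\leq1\}$. Consider $\Cl^{m+1}$ functions $A,B$ on $[-1,1]$ with
\begin{equation}\label{eq:ode}
 A(t)+B'(t)=\varepsilon^m\psi(t/\varepsilon),\qquad |A^{(l)}|,|B^{(l)}|\leq2L\quad(0\leq l\leq m+1).
\end{equation}
We claim that $\max_F(|A|+|B|)\geq c$ for some $c>0$ independent of $A$ and $B$. Otherwise a sequence of such pairs converges in $\Cl^m$ to a solution of the equation in \eqref{eq:ode} which vanishes on $F$ and for which $A^{(m)}$ is $2L$-Lipschitz. Then $|A|\leq2L\varepsilon^{m+1}$ by Taylor's formula. Integrating the equation gives $\varepsilon^{m+1}\int\psi\leq4L\varepsilon^{m+2}$, contrary to the choice of $\varepsilon$. This proves the claim.

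We divide $F$ into finitely many closed intervals $F_i$ of length at most $c/(8L)$. For every solution of \eqref{eq:ode} we then have $|A|+|B|\geq c/2$ on all of one of the $F_i$.

Fix an integer $J>32L^2/c^2$. We define finite families $\mathcal I_0,\dots,\mathcal I_J$ of intervals in $\mathbb T$ and positive integers $n_1<\dots<n_J$, starting with $\mathcal I_0=\{[-1,1]\}$. Given $\mathcal I_{j-1}$, choose $n_j$ so large that all its intervals are longer than $2/n_j$. To an interval in $\mathcal I_{j-1}$ with midpoint $y_0$ we assign the function
\begin{equation}\label{eq:block}
 (x,y)\mapsto(\varepsilon/n_j)^m\,\psi\big(n_j(y-y_0)/\varepsilon\big)\cos(n_jx)
\end{equation}
and the subintervals $y_0+F_i/n_j$. Let $\mathcal I_j$ consist of all these subintervals. Let $f$ be the sum of the functions \eqref{eq:block} over all intervals and all $j\leq J$. Their supports are pairwise disjoint. So $f$ is smooth, has mean zero, and its partial derivatives of order at most $m$ are bounded by one. Let $W$ be a vector field for $f$ as above.

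For an interval in $\mathcal I_{j-1}$ with midpoint $y_0$ and for $|t|\leq1$ set
\begin{align*}
 A(t)&=\frac{n_j^{m+1}}{\pi}\int_{\mathbb T}W_1(x,y_0+t/n_j)\sin(n_jx)\,dx,\\
 B(t)&=\frac{n_j^{m+1}}{\pi}\int_{\mathbb T}W_2(x,y_0+t/n_j)\cos(n_jx)\,dx .
\end{align*}
Comparing the coefficients of $\cos(n_jx)$ in $\dv W=f$ gives the equation in \eqref{eq:ode}. The bounds in \eqref{eq:ode} follow by integrating by parts $m+1-l$ times in $x$. For $l=0$ this also shows that, up to sign, $A(t)$ and $B(t)$ are real Fourier coefficients of frequency $n_j$ of the functions $\partial_x^{m+1}W_1(\cdot,y)$ and $\partial_x^{m+1}W_2(\cdot,y)$, where $y=y_0+t/n_j$.

Hence every interval in $\mathcal I_{j-1}$ contains an interval in $\mathcal I_j$ on which the sum of the squares of these two coefficients is at least $c^2/8$. Following nested intervals, we find some $y$ for which this holds for all $j=1,\dots,J$. Bessel's inequality gives
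\[
 Jc^2/8\leq\frac1\pi\int_{\mathbb T}|\partial_x^{m+1}W(x,y)|^2\,dx\leq4L^2,
\]
which contradicts the choice of $J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curv}]
Let $f$ be given by Lemma~\ref{lem:div} for $m=k-2$, and solve $(\partial_1^2+\partial_2^2)\lambda=f$ on $\mathbb T^2$. By Schauder theory $\lambda$ is of class $\Cl^{k-1}$, and after adding a constant it is positive. The metric $g=\lambda\delta$ has Gauss curvature
\[
 K=-\frac{f}{2\lambda^2}+\frac{|D\lambda|^2}{2\lambda^3}\in\Cl^{k-2}.
\]
So its product with a flat torus of dimension $n-2$ has a curvature tensor of class $\Cl^{k-2}$.

Suppose that this product is isometric to a manifold with a $\Cl^k$ metric or to a $\Cl^k$ submanifold of a Hilbert space. An isometry between $\Cl^{k-1}$ metrics is of class $\Cl^k$ \cite{CH70}, cf.\ \eqref{eq:christoffel}. Restricting it to a slice shows that $(\mathbb T^2,g)$ satisfies (a) with $\alpha=0$. By Theorem~\ref{thm:main} and Section~\ref{sub:sym} we have $g=h+S\omega$ on $\mathbb T^2$ with $h$ and $\omega$ of class $\Cl^k$. The operator $\tau\mapsto\partial_2^2\tau_{11}-2\partial_1\partial_2\tau_{12}+\partial_1^2\tau_{22}$ annihilates $S\omega$ and sends $g$ to $f$. Therefore
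\[
 f=\dv\,(\partial_1h_{22}-\partial_2h_{12},\;\partial_2h_{11}-\partial_1h_{12})
\]
is the divergence of a $\Cl^{k-1}$ vector field, contrary to its choice.
\end{proof}

\begin{thebibliography}{G\"u89b}

\bibitem[Bo81]{Bo81} J.-M.~Bony, Calcul symbolique et propagation des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires. \emph{Ann. Sci. \'Ecole Norm. Sup.} (4) 14 (1981), 209--246.

\bibitem[BK98]{BK98} D.~Burago and B.~Kleiner, Separated nets in Euclidean space and Jacobians of biLipschitz maps. \emph{Geom. Funct. Anal.} 8 (1998), 273--282.

\bibitem[CH70]{CH70} E.~Calabi and P.~Hartman, On the smoothness of isometries. \emph{Duke Math. J.} 37 (1970), 741--750.

\bibitem[Ch26]{Ch26} H.~Cheng, Bounded curvature manifolds without Euclidean isometric immersions of bounded mean curvature. arXiv:2609.19168 (2026).

\bibitem[DK81]{DK81} D.~M.~DeTurck and J.~L.~Kazdan, Some regularity theorems in Riemannian geometry. \emph{Ann. Sci. \'Ecole Norm. Sup.} (4) 14 (1981), 249--260.

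\bibitem[Gr86]{Gr86} M.~Gromov, \emph{Partial differential relations}. Springer, Berlin, 1986.

\bibitem[G\"u89a]{Gu89a} M.~G\"unther, On the perturbation problem associated to isometric embeddings of Riemannian manifolds. \emph{Ann. Global Anal. Geom.} 7 (1989), 69--77.

\bibitem[G\"u89b]{Gu89b} M.~G\"unther, Zum Einbettungssatz von J.~Nash. \emph{Math. Nachr.} 144 (1989), 165--187.

\bibitem[G\"u91]{Gu91} M.~G\"unther, Isometric embeddings of Riemannian manifolds. \emph{Proceedings of the International Congress of Mathematicians (Kyoto, 1990)}, Math. Soc. Japan, Tokyo, 1991, 1137--1143.

\bibitem[Ha82]{Ha82} R.~S.~Hamilton, The inverse function theorem of Nash and Moser. \emph{Bull. Amer. Math. Soc. (N.S.)} 7 (1982), 65--222.

\bibitem[HH06]{HH06} Q.~Han and J.-X.~Hong, \emph{Isometric embedding of Riemannian manifolds in Euclidean spaces}. Mathematical Surveys and Monographs, 130. Amer. Math. Soc., Providence, RI, 2006.

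\bibitem[Hi76]{Hi76} M.~W.~Hirsch, \emph{Differential topology}. Graduate Texts in Mathematics, 33. Springer, New York, 1976.

\bibitem[H\"o90]{Ho90} L.~H\"ormander, The Nash--Moser theorem and paradifferential operators. \emph{Analysis, et cetera}, Academic Press, Boston, 1990, 429--449.

\bibitem[Ja72]{Ja72} H.~Jacobowitz, Implicit function theorems and isometric embeddings. \emph{Ann. of Math.} (2) 95 (1972), 191--225.

\bibitem[KL21]{KL21} V.~Kapovitch and A.~Lytchak, Remarks on manifolds with two-sided curvature bounds. \emph{Anal. Geom. Metr. Spaces} 9 (2021), 53--64.

\bibitem[La24]{La24} C.~Lange, Regularity of the geodesic flow on submanifolds. arXiv preprint (2024).

\bibitem[Mc98]{Mc98} C.~T.~McMullen, Lipschitz maps and nets in Euclidean space. \emph{Geom. Funct. Anal.} 8 (1998), 304--314.

\bibitem[Na54]{Na54} J.~Nash, $C^1$ isometric imbeddings. \emph{Ann. of Math.} (2) 60 (1954), 383--396.

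\bibitem[Na56]{Na56} J.~Nash, The imbedding problem for Riemannian manifolds. \emph{Ann. of Math.} (2) 63 (1956), 20--63.

\bibitem[Pr97]{Pr97} D.~Preiss, Additional regularity for Lipschitz solutions of PDE. \emph{J. Reine Angew. Math.} 485 (1997), 197--207.

\bibitem[SS76]{SS76} I.~Kh.~Sabitov and S.~Z.~\v{S}efel, Connections between the order of smoothness of a surface and that of its metric. \emph{Siberian Math. J.} 17 (1976), 687--694.

\bibitem[Ze16]{Ze16} N.~Zerg\"ange, Isometrische Einbettung von geschlossenen Riemannschen Mannigfaltigkeiten. arXiv:1607.04259 (2016).

\end{thebibliography}
\end{document}
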